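\documentclass{article}
\usepackage{amsmath,amssymb,esint}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Riem}{{\rm Riem}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\bR}{{\bf R}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cH}{{\cal H}}

\begin{document}

\title{Integral bounds on curvature without non-collapsing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The purpose of this paper is to show that a bound on the Ricci curvature controls the full curvature tensor, in an integral sense, with no assumption on volume or topology. Throughout, $M$ is a complete Riemannian manifold of dimension $n\geq 4$ with
\begin{equation}\label{ric} |\Ric|\leq n-1. \end{equation}

\begin{thm}
There are $p=p(n)>1$ and $C=C(n)$ such that every unit ball in $M$ satisfies
$$\int_{B(x,1)}|\Riem|^{p}\leq C.$$
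\end{thm}

It follows that the scale-invariant energy $r^{2-n}\int_{B(x,r)}|\Riem|$, on which Chen and Donaldson base their study of singular limits \cite{CD}, has a universal bound for $r\leq1$. In a Ricci-flat manifold this holds for all $r$. By H\"older's inequality the energy is in fact small on collapsed balls:
$$\int_{B(x,1)}|\Riem|\leq C\,\Vol(B(x,1))^{1-1/p}.$$

The integral in Theorem 1 cannot be replaced by an average, as one sees by shrinking a Ricci-flat K3 surface. Also $p$ cannot exceed $3/2$. Indeed, the Gibbons-Hawking metric with potential $1+\frac1{2k}\sum_{j=1}^k|x-x_j|^{-1}$, where the $x_j$ are evenly spread through a unit cube, has $k$ Taub-NUT regions of size $1/k$ in a ball of fixed radius. These contribute a multiple of $k^{2p-3}$. Products with $\bR^{n-4}$ give examples in all dimensions. Our proof uses compactness and gives no explicit value of $p$.

One ingredient is a collapsed version of the exclusion of codimension $2$ singularities. As the cone angle tends to zero, the product of a two-dimensional cone with $\bR^{n-2}$ converges to a half-space. This cannot occur either.

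\begin{thm}
Let $(M_i,x_i)$ be complete orientable $n$-manifolds with $\sup|\Ric|\to0$ and $\Vol(B(x_i,1))\to0$, converging to a product $\bR^{n-2}\times Z$. Then $Z$ is a point, a circle or a line, and any renormalised limit measure is a multiple of the Riemannian volume.
\end{thm}

When $\Vol(B(x,1))\geq v>0$, Cheeger and Naber \cite{CN2} proved an $L^p$ curvature bound for all $p<2$, and Jiang and Naber \cite{JN} reached $p=2$. Their constants depend on $v$. The earlier results of Cheeger, Colding and Tian \cite{CCT}, Cheeger \cite{C} and Chen and Donaldson \cite{CD} also concern the non-collapsed case. For collapsed manifolds there are the $\epsilon$-regularity theorems of Cheeger and Tian \cite{CT}, in dimension $4$ with an assumed $L^2$ bound, and of Naber and Zhang \cite{NZ}, with a hypothesis on the local fundamental group. As far as we know, Theorem 1 is new even for Ricci-flat four-manifolds and with $p=1$.

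Theorem 1 can be compared with Petrunin's universal bound on the integral of scalar curvature under a lower sectional curvature bound \cite{P}. Yau's question whether a lower Ricci bound suffices (see \cite{N}) was recently answered in the negative by Hao and Zhu \cite{HZ} and by Xu \cite{X}. So Theorem 1 is false, even with $p=1$, if the upper bound in (\ref{ric}) is dropped.

The proof is organised around a {\it defect} $h(x,r)$, which measures the failure of $B(x,r)$ to split off $\bR^{n-3}$. The number $n-3$ appears because a Ricci-flat three-manifold is flat. We bound the energy of a ball in terms of its defect and its volume, by induction on scale. If the defect is large compared with a power of the volume, we subdivide the ball. Subdivision gives a gain because the points of a collapsed limit where $\bR^{n-3}$ does not split off are negligible in dimension $n-2$. Tangent cones of collapsed limits need not be cones, so this requires a new argument, which uses the heat kernel. If the defect is small compared with that power of the volume, the inductive hypothesis shows that the curvature is small on average. We then have a collapsed analogue of the $L^1$-flat limits of \cite{CD}. Toponogov comparison holds there, and gives enough control to run an elliptic estimate.

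Section 2 reduces Theorem 1 to two propositions, which are proved in Sections 3 and 4. Theorem 2 is proved in Section 5, independently of those sections. We rely throughout on the work of Cheeger, Colding and Naber.

\section{Set up and strategy}

Passing to a double cover, we assume that all manifolds are orientable. Positive constants $C,c$ depend only on $n$ unless we say otherwise. Let $v(x,r)$ be the volume of $B(x,r)$ divided by that of an $r$-ball in hyperbolic space. Thus $v\leq1$, and $v$ is non-increasing in $r$. We use freely the standard consequences of a lower Ricci bound: volume doubling, the Poincar\'e and segment inequalities, gradient estimates for harmonic functions, and cut-off functions with $r|\nabla\phi|+r^2|\Delta\phi|\leq C$ (see \cite{CC1}).

For a map $u$ to $\bR^k$, write $G$ for the matrix $(\langle\nabla u_j,\nabla u_l\rangle)$. A harmonic map on an $r$-ball is {\it $\epsilon$-splitting} if $|\nabla u|\leq1+\epsilon$ and the averages of $|G-I|^2$ and $r^2|\nabla^2u|^2$ are less than $\epsilon^2$. The first condition follows from the others on a smaller ball, with a different $\epsilon$. We shall quote the following facts about a pointed limit $X$ of $n$-manifolds $(M_i,x_i)$ with $\sup|\Ric|\to0$.

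\begin{itemize}
\item[(A)] $X$ splits off $\bR^k$ if and only if, for every $R$, there are $o(1)$-splitting maps $B(x_i,R)\to\bR^k$. Such maps subconverge, on the ball of half the radius, to the projection of a product structure (\cite{CC1}, \cite{CN2}).
\item[(B)] With a renormalised limit measure, $X$ is an ${\rm RCD}(0,n)$ space. As a metric measure space $X=\bR^j\times Y$, where $Y$ contains no line and is a point or an ${\rm RCD}(0,n-j)$ space \cite{G}. Geodesics do not branch \cite{D}. If the measure of $B(y,s)$ is proportional to $s^n$ then $X$ is a metric cone with vertex $y$ \cite{DG}. A collapsed limit has Hausdorff dimension at most $n-1$ \cite{CC2}. An ${\rm RCD}(0,2)$ space of dimension at most $1$ is a point or a one-manifold, possibly with boundary, with a locally concave density \cite{KL}.
\item[(C)] A non-collapsed limit is smooth and Ricci-flat outside a closed set of dimension at most $n-4$, and the convergence there is locally $C^{1,\alpha}$. Also, under (\ref{ric}), if $r\leq1$ and $v(x,r)\geq v_0$ then $r^{2p}\fint_{B(x,r)}|\Riem|^p\leq C(v_0,p)$ for $p<2$ (\cite{A}, \cite{CN2}).
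\end{itemize}

Call a harmonic map $u:B\to\bR^{n-3}$ {\it normalised} if $\fint_BG=I$. For $r<1$ put
$$h_0(x,r)=\min\Big(1,\ \inf_u\ r^2\fint_{B(x,r)}|\nabla^2u|^2\Big),$$
where $u$ runs over the normalised maps on $B(x,r)$, and put $h_0(x,r)=1$ for $r\geq1$. The defect is
$$h(x,r)=\sup_{R\geq r}\ (r/R)^4h_0(x,R).$$
So $r^4\leq h(x,r)\leq1$ for $r\leq1$. On a ball $B$ of radius $r<1$, any harmonic map $u$ to $\bR^{n-3}$ satisfies
\begin{equation}\label{poin}
\fint_B\Big|G-\fint_BG\Big|\leq Cr\Big(\fint_B|\nabla u|^2\Big)^{1/2}\Big(\fint_B|\nabla^2u|^2\Big)^{1/2},
\end{equation}
by the Poincar\'e inequality. Composing $u$ with a linear map, we also have
\begin{equation}\label{test}
h_0(B)\leq2r^2\fint_B|\nabla^2u|^2\qquad\hbox{if }\ \fint_BG\geq\tfrac12I.
\end{equation}

\begin{lem}
(a) If $D^{-1}\leq s/r\leq D$ and $d(x,y)\leq Dr$ then $h(y,s)\leq C(D)h(x,r)$.

(b) Let $0<s\leq1$. If $h(x,r)$ is sufficiently small, depending on $s$, then
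$$\fint_{B(x,2r)}h(y,sr)\,dy\leq Cs^2h(x,r).$$

(c) Suppose that $r_i\to0$ and $(M_i,r_i^{-1}d,x_i)$ converges to $X$. Then $h(x_i,r_i)\to0$ if and only if $X$ splits off $\bR^{n-3}$.
\end{lem}

If $B'\subset B$ are balls of comparable radii then $h_0(B')\leq Ch_0(B)$, with $C$ depending on the ratio. This follows from (\ref{poin}) and (\ref{test}) when $h_0(B)$ is small, and is trivial otherwise. Applying it to $B(y,R)\subset B(x,R+Dr)$ gives (a). For (b), use $r$ as the unit of length and choose a normalised $u$ on $B(x,10)$ with $\fint|\nabla^2u|^2\leq Ch(x,1)$. By (\ref{poin}) we can apply (\ref{test}) to $B(y,R)$ for $s\leq R\leq1$. Hence
$$h(y,s)\leq Cs^4h(x,1)+C\sum_R\ (s/R)^4R^2\fint_{B(y,R)}|\nabla^2u|^2,$$
summing over dyadic $R\in[s,1]$. Averaging in $y$ gives (b). Item (c) follows from (A).

A {\it collapsing sequence} is a sequence $(M_i,x_i,r_i)$ satisfying (\ref{ric}), with $r_i\to0$ and $v(x_i,r_i)\to0$. Let $\cX$ be the class of limits $(X,o,\nu)$ of the rescaled spaces $(M_i,r_i^{-1}d,x_i)$, with $\nu(B(o,1))=1$. By diagonal arguments $\cX$ is compact, and is closed under rescaling and change of base point. If $y_i\to y\in X$ then
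$$v(y_i,sr_i)/v(x_i,r_i)\to\hat v(y,s):=s^{-n}\nu(B(y,s)).$$
We pass to a subsequence along which $h(y_i,sr_i)/h(x_i,r_i)$ converges for a countable dense set of pairs $(y,s)$. By Lemma 1(a) there is then a positive function $\hat h$ such that, for all $y_i\to y$ and all $s$, this ratio eventually lies between $C^{-1}\hat h(y,s)$ and $C\hat h(y,s)$. We regard $\hat h$, defined up to a bounded factor, as part of the data of $X$. If $X$ splits off $\bR^{n-3}$, Lemma 1 gives
\begin{equation}\label{mass}
\sum_js^{n-2}\,\hat v(y_j,s)\,\hat h(y_j,s)\leq C
\end{equation}
for every $s$-separated set $\{y_j\}$ in $\overline B(o,1)$, with $s\leq1$.

\begin{prop}
There is a $\tau=\tau(n)\in[19/20,1)$ such that, for every $X\in\cX$ and $\epsilon>0$, the ball $\overline B(o,1)$ has a finite cover by balls $B(y_j,s_j)$ with $s_j\leq\epsilon$ and
$$\sum_js_j^{n-2}\,\hat h(y_j,s_j)^\tau\leq\epsilon.$$
\end{prop}

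Fix this $\tau$ and put $a=\frac54(\tau-\frac12)$, so that $\frac12<a<\frac58$. Given $\Lambda\geq7$, let $p=1+1/\Lambda$ and define the following functions of $(x,r)$:
$$F=r^{2p-n}\int_{B(x,r)}|\Riem|^p,\qquad\Theta=\Lambda^4\,h\,v^{-5/4},$$
\begin{equation}\label{Phi}
\Phi=\Lambda^{4\tau-1}h^\tau+\Lambda v^ah^{1/2}=\Lambda^{-1}v^{5\tau/4}\big(\Theta^\tau+\Theta^{1/2}\big).
\end{equation}

\begin{prop}
There is a $\Lambda=\Lambda(n)$ such that $F(x,r)\leq\Phi(x,r)$ whenever $r\leq1/\Lambda$.
\end{prop}

Theorem 1 follows, since $\Phi\leq2\Lambda^3$ and a unit ball is covered by $C\Lambda^n$ balls of radius $1/\Lambda$.

\section{The main proof}

In this section we prove Proposition 2, assuming Proposition 1 and Theorem 2.

\subsection{Non-collapsed balls}

Let $u$ be a harmonic map to $\bR^{n-3}$ and write $\Gamma=\nabla^2u$. The commutation formula expresses $\Riem(\cdot,\cdot)\nabla u_j$ in terms of $\nabla\Gamma$. Where $\frac12I\leq G\leq2I$, the remaining components of $\Riem$ form a curvature tensor on a three-dimensional space, which is determined by its Ricci contraction. At such points, therefore,
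\begin{equation}\label{alg}
|\Riem|\leq C\big(|\nabla\Gamma|+|\Ric|\big).
\end{equation}
Commuting derivatives and using the Bianchi identity we get
\begin{equation}\label{pde}
\Delta\Gamma=\Riem*\Gamma+{\rm div}A,\qquad A=\Ric*\nabla u,
\end{equation}
where $*$ denotes a universal contraction. This use of splitting maps to control curvature follows \cite{C} and \cite{JN}.

\begin{lem}
Given $v_0>0$ there are $\epsilon,C>0$ with the following properties, for any ball with $r\leq1$ and $v(x,r)\geq v_0$.

(a) Suppose that $r\leq\epsilon$ and that $u:B(x,10r)\to\bR^{n-3}$ is harmonic, with $|\fint G-I|\leq\epsilon$ and $r^2\fint|\Gamma|^2\leq\epsilon$. Then $\frac12I\leq G\leq2I$ on $B(x,2r)$ and
$$\int_{B(x,r)}|\Riem|^2\leq C\int_{B(x,2r)}\big(r^{-2}|\Gamma|^2+|\Ric|^2\big).$$

(b) $F(x,r)\leq Ch(x,r)^{1/2}$, for every $\Lambda\geq7$.
\end{lem}

Rescale so that $r=1$. Along any sequence as in (a) with $\epsilon\to0$, the limit is locally a product with $\bR^{n-3}$ on the ball of radius $3$. By (C) it has no singular points there. So for small $\epsilon$ the harmonic radius is bounded below on $B(x,5/2)$. Schauder estimates give $|\Gamma|\leq C$ on $B(x,9/4)$, and then (\ref{poin}) shows that $G$ is uniformly close to $I$ on $B(x,2)$. Pair (\ref{pde}) with $\phi^2\Gamma$, for a cut-off function $\phi$ supported in $B(x,2)$, to get
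$$\int\phi^2|\nabla\Gamma|^2\leq C\int_{B(x,2)}\big(|\Gamma|^2+|\Ric|^2\big)+C\int\phi^2|\Riem||\Gamma|.$$
By (\ref{alg}) and the Cauchy-Schwarz inequality the last term can be absorbed. This proves (a). Item (b) follows from (a) when $h$ is small, recalling that $h\geq r^4$, and from (C) otherwise.

\subsection{Balls which are almost flat on average}

Put
$$E(x,r)=r^2\fint_{B(x,12r)}|\Riem|.$$
Since $5\tau/4-1>1/8$, H\"older's inequality, (\ref{Phi}) and Lemma 1(a) show that, for $r\leq1/12$,
\begin{equation}\label{flat}
E(x,r)^p\leq C(D)\,\Lambda^{\tau-1}v(x,r)^{1/8}
\end{equation}
whenever $F(x,12r)\leq\Phi(x,12r)$ and $\Theta(x,r)\leq D\Lambda$. This is how the inductive hypothesis will produce flatness.

\begin{lem}
Suppose that $r\leq1$ and $E(x,r)\leq\epsilon^{3n+1}$, where $0<\epsilon\leq1$. For any $y,z\in B(x,2r)$ there is a point $w$, within distance $\frac12d(y,z)+C\epsilon r$ of both, such that for all $q\in B(x,2r)$
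\begin{equation}\label{top}
d(q,w)^2\geq\tfrac12d(q,y)^2+\tfrac12d(q,z)^2-\tfrac14d(y,z)^2-C\epsilon r^2.
\end{equation}
\end{lem}

Rescale so that $r=1$. Let $J(q,q')$ be the least integral of $|\Riem|$ along a minimal geodesic from $q$ to $q'$. The second variation formula, applied to linear multiples of parallel fields, bounds the Hessian of $\frac12d(q,\cdot)^2$ at $q'$ above by $1+CJ(q,q')$, in the support sense, for $q,q'\in B(x,6)$. Let $\gamma$ be a minimal geodesic from $y'$ to $z'$, with midpoint $w$, and set
$$\eta(q,y',z')=\Big(\tfrac12d(q,y')^2+\tfrac12d(q,z')^2-\tfrac14d(y',z')^2-d(q,w)^2\Big)_+.$$
The squared distance is semiconcave along $\gamma$, so $\eta\leq C\int_\gamma J(q,\cdot)$. Two applications of the segment inequality show that the average of $\eta$ over $B(x,3)^3$ is at most $C\epsilon^{3n+1}$. Hence there are $y',z'$ within $\epsilon$ of $y,z$ for which the average over $q$ is at most $C\epsilon^{n+1}$. Since $\eta$ is Lipschitz in $q$, it is at most $C\epsilon$ for all $q\in B(x,2)$. This proves the lemma.

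Suppose that $X\in\cX$ and that $E(x_i,Rr_i)\to0$ for arbitrarily large $R$. Then any two points of $X$ have a midpoint satisfying (\ref{top}), with $\epsilon=0$, for all $q$. By non-branching, two interior points of a minimal geodesic have only one midpoint. So the inequality holds along every minimal geodesic, and {\it $X$ is an Alexandrov space of non-negative curvature}.

Adapting the terminology of \cite{BGP}, we say that $(x,r)$ is {\it $\delta$-strained} if there are points $y_1^\pm,\dots,y_{n-2}^\pm$ within distance $(1+\delta)r$ of $x$ such that $d(y_j^+,y_j^-)\geq(2-\delta)r$ and all other mutual distances are at least $(\sqrt2-\delta)r$. Let $w,w'$ be the points which Lemma 3 assigns to the pairs $(x,y)$ and $(x,y')$, where $y,y'$ are two of these points. Using (\ref{top}) for $w$ with $q=y'$, and then for $w'$ with $q=w$, we get
$$d(w,w')^2\geq\tfrac14d(y,y')^2-C\epsilon r^2.$$
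Thus for $\delta\leq1/2$ and small $E(x,r)$,
\begin{equation}\label{persist}
(x,r)\hbox{ is $\delta$-strained}\ \Longrightarrow\ (x,r/2)\hbox{ is $\big(\delta+CE(x,r)^{1/(3n+1)}\big)$-strained.}
\end{equation}

Define $\theta$ by $1/\theta=1+\frac54(1-\tau)$. Then $16/17\leq\theta<1$ and
\begin{equation}\label{exps} 5/8-1/\theta=a-1. \end{equation}

\begin{lem}
There is a $\delta=\delta(n)\in(0,1/2)$ with the following property. Suppose that $r\leq\delta^2$ and $v(x,r)\leq\delta$. Suppose that $(x,R)$ is $\delta$-strained and $E(x,R)\leq\delta$ for each $R=2^kr$ in $[r,r/\delta]$. Then $v(x,r/2)\geq2^\theta v(x,r)$.
\end{lem}

If not, counterexamples with $\delta\to0$ give a limit $X\in\cX$ of non-negative curvature in which $(o,2^k)$ is $0$-strained for all $k\geq0$. Letting $k\to\infty$ we get $n-2$ orthogonal lines, so $X$ splits off $\bR^{n-2}$. By Theorem 2, $X$ is a flat manifold of dimension at most $n-1$ and $\nu$ is a multiple of its volume. Then $\hat v(o,1/2)\geq2\hat v(o,1)$, a contradiction. We fix this $\delta$ for the rest of Section 3.

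\subsection{The estimate on strained balls}

\begin{prop}
Let $(M_i,y_i,t_i)$ be a collapsing sequence, and define $F,\Phi,\Theta$ on $M_i$ using parameters $\Lambda_i\to\infty$. Suppose that $\Theta(y_i,t_i)$ is bounded and that, for every $x\in B(y_i,2t_i)$,
\begin{itemize}
\item $(x,t_i)$ is $\delta/2$-strained;
\item $F(x,s)\leq\Phi(x,s)$ for all $s\leq12t_i$.
\end{itemize}
Then $F(y_i,t_i)/\Phi(y_i,t_i)\to0$.
\end{prop}

We take $i$ large, drop it from the notation and use $t_i$ as the unit of length. Constants may depend on the bound for $\Theta$. Put $v_*=v(y,1)$ and $h_*=h(y,1)$, so that
\begin{equation}\label{star}
h_*\leq C\Lambda^{-4}v_*^{5/4},\qquad|\Ric|\leq Ch_*^{1/2}.
\end{equation}
Let $\sigma$ be the volume measure divided by $\Vol(B(y,1))$. Choose a normalised map $u$ on $B(y,10)$ with $\int|\Gamma|^2d\sigma\leq Ch_*$. Then $|\nabla u|\leq C$ on $B(y,5)$.

\medskip\noindent{\bf Step 1. A stopping radius.}
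For $x\in B(y,2)$, let $\rho(x)$ be the largest $s\in\{1,\frac12,\frac14,\dots\}$ such that
\begin{equation}\label{stop}
s^2\fint_{B(x,s)}|\Gamma|^2>\Lambda^{-3}v(x,s)^{5/4}\qquad\hbox{or}\qquad v(x,s)>\delta.
\end{equation}
On each manifold $\rho$ has a positive lower bound, because $v(x,s)\to1$ uniformly as $s\to0$. The first alternative forces $s^{n-2}\leq C/\Lambda$ and the second forces $s^n\leq Cv_*$. So $\sup\rho\to0$ as $i\to\infty$. We claim that, for $\rho=\rho(x)\leq s\leq1$,
\begin{equation}\label{claim}
v(x,s)\leq C(\rho/s)^\theta v(x,\rho),\qquad\fint_{B(x,s)}|G-I|\leq C\Lambda^{-3/2},\qquad\Theta(x,s)\leq C\Lambda.
\end{equation}

We show by downward induction that $v(x,s/2)\geq2^\theta v(x,s)$ for dyadic $s$ with $\rho<s\leq\delta$. Suppose this is known at the larger dyadic radii in that range. Then $v(x,R)\leq C(s/R)^\theta$ for dyadic $R\in[s,1]$, so any fixed positive power of $v(x,R)$ has bounded sum over these $R$. Neither alternative of (\ref{stop}) holds at any of them. Summing (\ref{poin}) gives the second inequality of (\ref{claim}) at all radii in $[s,1]$. The third then follows from (\ref{test}), (\ref{star}) and the monotonicity of $v$.

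By (\ref{flat}), the sum of $E(x,R)^{1/(3n+1)}$ over these $R$ now tends to zero as $i\to\infty$, uniformly in $x$ and $s$. So by (\ref{persist}) all the pairs $(x,R)$ are $\delta$-strained, and Lemma 4 completes the inductive step. This proves (\ref{claim}) for $s\geq2\rho$. Doubling and Lemma 1(a) extend it to $s\geq\rho$.

Taking $s=1$, and using $v\leq1$, we obtain
\begin{equation}\label{rho}
v_*\leq C\rho^\theta v(x,\rho),\qquad\rho\geq\rho\,v(x,\rho)^{5/8}\geq c\,v_*^{1/\theta}.
\end{equation}

\medskip\noindent{\bf Step 2. The balls to be removed.}
Call $x$ {\it bad} if the first alternative of (\ref{stop}) holds at $s=\rho(x)$, and {\it good} otherwise. Choose finitely many disjoint balls $B_j=B(x_j,\rho_j)$, with $x_j$ bad and $\rho_j=\rho(x_j)$, such that the $5B_j$ cover the bad points. Put
$$\sigma_j=\sigma(B_j),\qquad e_j=\Lambda^{-3}v(x_j,\rho_j)^{5/4}.$$
Then $e_j\geq h_*$ by (\ref{star}), and disjointness gives
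\begin{equation}\label{pack}
\sum_j\sigma_j\rho_j^{-2}e_j\leq Ch_*.
\end{equation}
By (\ref{claim}) we have $\Phi(x_j,10\rho_j)\leq C\Lambda^{4\tau-1}e_j^\tau\leq C\Lambda^{4\tau-1}h_*^{\tau-1}e_j$. By (\ref{rho}) we have $\rho_j^n\leq C\sigma_j\rho_j^\theta$, and $\theta-2p\geq-3/2$. So the hypothesis $F\leq\Phi$ and (\ref{pack}) give
\begin{equation}\label{badpart}
\sum_j\int_{10B_j}|\Riem|^p\leq C\sum_j\rho_j^{n-2p}\Phi(x_j,10\rho_j)\leq C(\sup\rho)^{1/2}\Lambda^{4\tau-1}h_*^\tau.
\end{equation}
This is $o(\Phi(y,1))$.

Take cut-off functions $\phi_0$ for $B(y,1)\subset B(y,2)$ and $\phi_j$ for $5B_j\subset10B_j$. Let $\chi$ be the minimum of $\phi_0$ and all the $1-\phi_j$. Then $\chi=1$ on $B(y,1)\setminus\bigcup10B_j$. Since $\chi$ is a minimum we have, in the sense of distributions,
$$\Delta\chi\leq CW,\qquad|\nabla\chi|\leq CW,\qquad\hbox{where }\ W=1_{B(y,2)}+\sum_j\rho_j^{-2}1_{10B_j}.$$
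Put $k=h_*^{1/2}v_*^{a-1}$. By (\ref{star}) and (\ref{exps}),
$$h_*^{1/2}\leq k\leq1,\qquad\Lambda^{3/2}h_*v_*^{-1/\theta}\leq Ck.$$
We claim that
\begin{equation}\label{three}
\int W\,d\sigma\leq C,\qquad\int W|\Gamma|\,d\sigma\leq Ck,\qquad\int\chi|\Riem||\Gamma|\,d\sigma\leq Ck.
\end{equation}
The first follows from (\ref{pack}). For the second, (\ref{stop}) fails at $s=16\rho_j$, so the average of $|\Gamma|$ over $10B_j$ is at most $Ce_j^{1/2}/\rho_j$. By (\ref{pack}) and (\ref{rho}),
$$\sum_j\sigma_j\rho_j^{-3}e_j^{1/2}\leq Ch_*\max_j\big(\rho_je_j^{1/2}\big)^{-1}\leq C\Lambda^{3/2}h_*v_*^{-1/\theta}\leq Ck.$$

For the third, note that all points with $\chi>0$ are good. Cover the good points by balls $5B'_j$, where the $B'_j$ are disjoint and of the form $B(x,\rho(x))$ with $x$ good. The balls $10B'_j$ have bounded overlap. Indeed, suppose that two of them meet, with centres $x,x'$ and $\rho(x')\leq\rho(x)$. Then $v(x',\rho(x))\geq c\delta$, and (\ref{claim}) at $x'$ gives $\rho(x')\geq c\rho(x)$. By (\ref{stop}) and (\ref{claim}), Lemma 2(a) applies to each $5B'_j$. Hence (\ref{alg}) holds wherever $\chi>0$, and
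$$\int\chi|\Riem||\Gamma|\,d\sigma\leq\frac C{\inf\rho}\int_{B(y,3)}\big(|\Gamma|^2+h_*\big)d\sigma\leq Ch_*v_*^{-1/\theta}\leq Ck.$$

\medskip\noindent{\bf Step 3. The elliptic estimate.}
We treat (\ref{pde}) as an equation with right hand side in $L^1$, in the manner of Boccardo and Gallou\"et \cite{BG}. Define $\psi$ by $\psi(0)=\psi'(0)=0$ and
$$\psi''(t)=k^{1/2}(k^2+t^2)^{-3/4}.$$
The function $\Psi(\xi)=\psi(|\xi|)$ on tensors is smooth, with
$$0\leq\Psi\leq C|\xi|,\qquad|D\Psi|\leq C,\qquad\psi''(|\xi|)\leq D^2\Psi\leq1/k.$$
Integrate the identity $\Delta\Psi(\Gamma)=D^2\Psi(\nabla\Gamma,\nabla\Gamma)+D\Psi(\Delta\Gamma)$ against $\chi\,d\sigma$, using (\ref{pde}). This gives
$$\int\chi D^2\Psi(\nabla\Gamma,\nabla\Gamma)\leq C\int\big(W|\Gamma|+\chi|\Riem||\Gamma|+W|A|\big)+\int\chi D^2\Psi(\nabla\Gamma,A).$$
Since $|A|\leq Ck$ we have $D^2\Psi(A,A)\leq Ck$. So (\ref{three}) and the Cauchy-Schwarz inequality give $\int\chi\psi''(|\Gamma|)|\nabla\Gamma|^2d\sigma\leq Ck$. By H\"older's inequality,
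$$\int\chi|\nabla\Gamma|^{8/7}d\sigma\leq(Ck)^{4/7}\Big(\int\chi\,k^{-2/3}(k^2+|\Gamma|^2)\,d\sigma\Big)^{3/7}\leq Ck^{8/7}.$$
Now use (\ref{alg}), recalling that $1\leq p\leq8/7$ and $k\leq1$. In terms of the Riemannian volume,
$$\int\chi|\Riem|^p\leq Cv_*k=Cv_*^ah_*^{1/2}\leq C\Lambda^{-1}\Phi(y,1).$$
Together with (\ref{badpart}), this proves Proposition 3.

\subsection{The main argument}

Suppose that Proposition 2 is false. Then there are $\Lambda_i\to\infty$ and balls $B(x_i,r_i)\subset M_i$ with $r_i\leq1/\Lambda_i$ and $F>\Phi$. If there is another ball with $F>\Phi$, of radius at most $r_i/2$ and with centre within $\Lambda_ir_i$ of $x_i$, we pass to it and repeat. The centres stay in a compact set, on which all sufficiently small balls have $v\geq1/2$. Such balls satisfy $F\leq\Phi$ when $i$ is large, by Lemma 2(b). So the process stops, and we may assume that
\begin{equation}\label{ind}
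F(y,s)\leq\Phi(y,s)\qquad\hbox{for }s\leq r_i/2,\ \ d(y,x_i)\leq\Lambda_ir_i.
\end{equation}
Lemma 2(b) also shows that $v(x_i,r_i)\to0$. We take a limit $X\in\cX$.

Write $\Phi_i=\Phi(x_i,r_i)$. If finitely many open balls $B(y_j,s_j)$ cover $\overline B(o,1)$, and $y_{j,i}\to y_j$, then since $p\to1$ we have
\begin{equation}\label{cover}
1\leq\sum_js_j^{n-2}\limsup_{i\to\infty}\frac{F(y_{j,i},s_jr_i)}{\Phi_i}.
\end{equation}
We shall find a cover violating this. After passing to a subsequence there are two cases.

\medskip\noindent{\bf Case 1. $\Theta(x_i,r_i)\to\infty$.} The same then holds on each fixed ball in the limit, so the first term of $\Phi$ dominates there. By (\ref{ind}), if $s_j\leq1/2$ the corresponding term of (\ref{cover}) is at most $Cs_j^{n-2}\hat h(y_j,s_j)^\tau$. This contradicts Proposition 1.

\medskip\noindent{\bf Case 2. $\Theta(x_i,r_i)$ is bounded.} Then $h(x_i,r_i)\to0$, so $X=\bR^{n-3}\times Y$. Covering by balls of radius $r_i/2$ and using (\ref{ind}) and (\ref{flat}), we see that $E(x_i,Rr_i)\to0$ for every $R$. So $X$ and $Y$ have non-negative curvature.

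Call $z\in Y$ {\it exceptional} if no comparison angle at $z$ exceeds $\pi-\delta/10$. The exceptional points have no accumulation point, by the following standard argument \cite{BGP}. If distinct points $z_l$ converge to $z$, we can choose $l,m$ so that the directions from $z$ to $z_l,z_m$ are close and $d(z,z_l)\ll d(z,z_m)$. The comparison triangle for $z,z_l,z_m$ then has angle close to $\pi$ at $z_l$.

Let $S$ be the set of points of $\overline B(o,1)$ which lie over exceptional points, and let $\{y_j\}$ be a maximal $s$-separated subset of $S$. It has $O(s^{3-n})$ elements as $s\to0$. By the product structure, $c\leq\hat v(y_j,s)\leq Cs^{-3}$. By (\ref{ind}), (\ref{mass}) and H\"older's inequality, the contribution of the balls $B(y_j,s)$ to (\ref{cover}) is at most
$$C\sum_js^{n-2}\big(\hat h^\tau+\hat v^a\hat h^{1/2}\big)(y_j,s)=O\big(s^{1-\tau}+s^{2-3a}\big).$$
Since $a<2/3$, we can fix $s\leq1/2$ so that this is less than $1/2$.

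Let $y$ be a point of $\overline B(o,1)$ outside these balls. By continuity and monotonicity of comparison angles there is a $t\leq1/24$ such that $(x,t)$ is $\delta/4$-strained for every $x\in B(y,3t)$. Here $n-3$ pairs of points come from the Euclidean factor and one pair from $Y$. By Proposition 3, the ball $B(y,t)$ contributes zero to (\ref{cover}). Finitely many such balls complete the cover, and we have a contradiction. This proves Proposition 2.

\section{Completion of proof}

It remains to prove Proposition 1, still assuming Theorem 2.

\subsection{Points with nearly conical volume growth}

\begin{lem}
There is an $\epsilon_0=\epsilon_0(n)>0$ such that, for $X\in\cX$ and $s\leq1$, the set of $y\in\overline B(o,1)$ with $\hat v(y,s)\leq s^{-\epsilon_0}$ can be covered by $Cs^{5/2-n}$ balls of radius $s$.
\end{lem}

The proof uses the counting method of Cheeger and Naber \cite{CN1}. Call $y$ a vertex if $\hat v(y,\cdot)$ is constant. By (B), $X$ is a cone about each vertex, so the segment between two vertices extends to a line. Writing $X=\bR^j\times Y$ as in (B), all vertices therefore lie in one copy of $\bR^j$. If $j\geq n-2$ there are no vertices, by Theorem 2. So the vertices always lie in a Euclidean space of dimension at most $n-3$.

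By compactness of $\cX$, there is a $C_0=C_0(n)$ with the following property. For each $\lambda\in(0,1)$ there is an $\eta>0$ such that, in any closed $t$-ball, the points with
\begin{equation}\label{cone}
\hat v(y,\eta t)\leq(1+\eta)\hat v(y,t/\eta)
\end{equation}
can be covered by $C_0\lambda^{3-n}$ balls of radius $\lambda t$. The whole ball can be covered by $C_0\lambda^{-n}$ such balls. Fix $\lambda$ with $2C_0\leq\lambda^{-1/4}$, and let $\lambda^{J+1}<s\leq\lambda^J$.

If $\hat v(y,s)\leq s^{-\epsilon_0}$ then, by monotonicity of $\hat v$, (\ref{cone}) fails for at most $L=C(1+\epsilon_0J)$ of the scales $t=1,\lambda,\dots,\lambda^{J-1}$. There are at most $2^J$ possible sets of such scales. Covering scale by scale for each set, we use at most $(2C_0)^J\lambda^{(3-n)J-3L}$ balls of radius $\lambda^J$. For small $\epsilon_0$ this is at most $C\lambda^{(5/2-n)J}$, which proves the lemma.

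\subsection{Proof of Proposition 1}

The remaining points are handled by the following result, which needs only a lower curvature bound. It is proved in 4.3.

\begin{thm}
Let $(Y,\nu)$ be an ${\rm RCD}(0,N)$ space with $N\geq4$, and let $\epsilon>0$. Let $Z$ be the set of points $y$ such that some tangent cone at $y$ contains no line, and $\nu(B(y,r))\geq r^{N-\epsilon}$ for all sufficiently small $r$. Then $\cH^{N-2}(Z)=0$.
\end{thm}

Choose $\tau\in[19/20,1)$ with $\epsilon_0\tau/(1-\tau)\geq3$. Put $\zeta(y,s)=s^{n-2}\hat h(y,s)^\tau$. Call a subset of $X$ {\it null} if it has countable covers by balls for which both the radii and the sum of the values of $\zeta$ are arbitrarily small. We want to show that every $X\in\cX$ is null. Since the base point can be changed, this is equivalent to Proposition 1.

Suppose first that $X$ splits off $\bR^{n-3}$. For a maximal $s$-separated set in $\overline B(o,1)$, H\"older's inequality, (\ref{mass}) and Lemma 5 give
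$$\sum s^{n-2}\hat h^\tau\leq C\Big(\sum s^{n-2}\hat v^{-\tau/(1-\tau)}\Big)^{1-\tau}\leq C\big(s^{1/2}+s\big)^{1-\tau}.$$
Here $s^{1/2}$ comes from the points with $\hat v\leq s^{-\epsilon_0}$, and $s$ comes from the others, of which there are at most $Cs^{-n}$. So $X$ is null.

We continue by downward induction on the dimension of the Euclidean factor, as in Federer's dimension reduction. Let $X=\bR^j\times Y$, where $j\leq n-4$ and $Y$ contains no line. By Lemma 1(c) the numbers $h(x_i,r_i)$ are bounded below. So $\hat h$ is bounded, and sets of $\cH^{n-2}$-measure zero are null. Summing Lemma 5 over dyadic $s$, we see that $\cH^{n-2}$-almost every $y$ has $\hat v(y,s)\geq s^{-\epsilon_0/2}$ for all small $s$. Apply Theorem 3 to $Y$, with $N=n-j$ and $\epsilon=\epsilon_0/4$. It shows that, for $y$ outside a null set, every tangent cone of $X$ at $y$ splits off $\bR^{j+1}$.

These tangent cones belong to $\cX$, with functions $\hat h$ given, up to bounded factors, by limits of $\hat h(\cdot,st)/\hat h(y,t)$ as $t\to0$. They are null by induction. So, by compactness, for any $\eta>0$ and all sufficiently small $t$, the ball $B(y,t)$ has a finite cover by balls of radius at most $t/4$ with $\sum\zeta\leq\eta\,\zeta(y,t)$.

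Fix $\eta$ and let $A_l$ be the set of $y$ for which this holds for all $t\leq1/l$. In such a cover, discard the balls which miss $A_l$, and replace each of the others by a ball of twice the radius centred in $A_l$. By Lemma 1(a) this increases $\zeta$ by at most a factor $C$. Taking $\eta=1/(2C)$, we have covered $A_l\cap B(y,t)$ by balls centred in $A_l$, of radius at most $t/2$, with $\sum\zeta\leq\frac12\zeta(y,t)$. Iteration shows that $A_l$ is null. Hence $X$ is null, and Proposition 1 is proved.

\subsection{Points where no line splits: proof of Theorem 3}

The idea is that the gradient term in the Li-Yau inequality vanishes on $Z$, so the inequality is linear there. We pair it with the heat kernel killed on $Z$, and obtain a monotonicity formula which limits the size of $Z$.

Let $H_t$ be the heat kernel of $Y$ and $P_t$ the heat semigroup. We use the two-sided Gaussian bounds for $H_t$, the estimate $\sqrt t|\nabla H_t|+t|\partial_tH_t|\leq CH_{Ct}$, the Bakry-\'Emery inequality $|\nabla P_tf|^2\leq P_t|\nabla f|^2$, and the Li-Yau and Harnack inequalities. See \cite{J} for all of these.

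The set $Z$ is Borel, since the spaces which split off a line form a closed class. We may assume that $\epsilon\leq1$. Suppose that $\cH^{N-2}(Z)>0$. By Frostman's lemma \cite{H} there is a probability measure $\mu$ on a compact set $S\subset Z$ with
$$\mu(B(y,r))\leq Cr^{N-2},\qquad\nu(B(y,r))\geq cr^{N-\epsilon}\qquad(y\in S,\ r\leq1).$$
In this subsection constants may depend on $Y$, $S$, $\mu$ and $\epsilon$. The Gaussian bounds give
\begin{equation}\label{kato}
P_t\mu\leq Ct^{\epsilon/2-1}\qquad(t\leq1).
\end{equation}

\medskip\noindent{\bf Step 1. Gradients vanish on $S$.}
Fix $x\in S$ and put $f_s=H_s(x,\cdot)$. We claim that, for all $s>0$ and $y\in S$,
\begin{equation}\label{van}
\lim_{\sigma\to0}P_\sigma\big(|\nabla f_{s-\sigma}|^2/f_{s-\sigma}\big)(y)=0.
\end{equation}
The function in brackets is bounded, by the Li-Yau inequality, and $f$ is bounded below near $(y,s)$. So it suffices to consider $P_\sigma|\nabla f_{s-\sigma}|^2(y)$. By the Bakry-\'Emery inequality this decreases to a limit $c_0\geq0$ as $\sigma$ decreases to $0$.

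Take any tangent cone at $y$, with scales $t_l\to0$ and base point $o$. In the rescaled metrics, the functions $(f_{s-t_l^2\sigma}-f_s(y))/t_l$ are uniformly Lipschitz and their Laplacians tend to zero uniformly. They subconverge to a Lipschitz harmonic function $g$, independent of $\sigma$. The convergence is locally strong in $W^{1,2}$ \cite{AH}, and the heat kernels converge. Hence $P_\sigma|\nabla g|^2(o)=c_0$ for all $\sigma>0$.

Now $P_\sigma|\nabla g|^2-|\nabla g|^2$ is non-negative, and its image under $P_1$ vanishes at $o$. So it is zero. Thus $|\nabla g|^2$ is bounded and harmonic, and hence is the constant $c_0$. If $c_0>0$, the tangent cone splits off a line (\cite{G}, \cite[Lemma 1.21]{ABS}). Since $y\in Z$, we must have $c_0=0$.

\medskip\noindent{\bf Step 2. A supersolution.}
Let $\frac12\leq b\leq1$ and $N_b=N(1+b)^2/(4b)\geq N$. Put
$$q_s=s^b(N_bf_s+2s\partial_sf_s),\qquad Q_s=q_s-2s^{b+1}|\nabla f_s|^2/f_s.$$
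Thus $Q_s=s^bf_s(N_b+2L_s)$, where $L_s=s\Delta\log f_s$, and $Q_s\geq0$ by the Li-Yau inequality. The Bochner inequality for $\log f_s$ gives
$$\frac d{ds}P_{t-s}\big(f_s\Delta\log f_s\big)\geq\frac2NP_{t-s}\big(f_s(\Delta\log f_s)^2\big)$$
in the weak sense. This is the inequality underlying the Baudoin-Garofalo proof of the Li-Yau estimate; on ${\rm RCD}$ spaces see \cite{GM} and \cite[Section 5]{J}. It follows that
$$\frac d{ds}P_{t-s}Q_s\geq s^{b-1}P_{t-s}\Big(f_s\big(bN_b+2(b+1)L_s+\tfrac4NL_s^2\big)\Big)\geq0,$$
since the quadratic is a perfect square. So $Q_t\geq P_{t-s}Q_s$ almost everywhere, for $s<t$.

\medskip\noindent{\bf Step 3. The monotonicity formula.}
Let $V=\kappa\mu$, where $\kappa$ is large. No constants below will depend on $\kappa$ or $b$. For time-dependent kernels write
$$(A\star B)_t(x,z)=\int_0^t\!\!\int A_l(x,y)B_{t-l}(y,z)\,dV(y)\,dl.$$
By (\ref{kato}), $V$ is a measure of Kato class and the series $K=H-H\star H+\cdots$ converges. Its sum is the heat kernel of $\Delta-V$: a symmetric semigroup kernel with
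$$0\leq K\leq H,\qquad H=K+K\star H.$$
(These properties follow from the case of bounded potentials by mollifying $V$, since (\ref{kato}) makes the convergence of the series uniform.) Integrating the last identity, we get
\begin{equation}\label{pi}
\pi_t(z):=\int_0^t\!\!\int K_l(z,y)\,dV(y)\,dl\leq1.
\end{equation}

We claim that
\begin{equation}\label{bal}
q_t(x)\geq\int_0^t\!\!\int K_l(x,y)\,q_{t-l}(y)\,dV(y)\,dl.
\end{equation}
Put $Q_s=0$ for $s\leq0$. For $\eta>0$ let $\omega_s=(Q_s-P_\eta Q_{s-\eta})/\eta\geq0$, and define at every point
$$Q^\eta_t=\int_0^tP_{t-s}\omega_s\,ds=\frac1\eta\int_{t-\eta}^tP_{t-s}Q_s\,ds.$$
The integrals are finite because $0\leq Q_s\leq Cs^bf_{Cs}$. Since $K\star H\leq H$, the first expression shows that (\ref{bal}) holds with $Q^\eta$ in place of $q$. By (\ref{van}), the second shows that $Q_t^\eta\to q_t$ at every point of $S$ as $\eta\to0$. So (\ref{bal}) follows from Fatou's lemma.

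Now let $x$ vary, and put
$$T(t)=\int H_t(x,x)\,dV(x),\qquad m(l,t)=\iint K_l(x,y)H_{t-l}(x,y)\,dV(x)\,dV(y),$$
$$I_\alpha(t)=t^\alpha T(t)-\int_0^t(t-l)^\alpha m(l,t)\,dl\qquad(\alpha>0).$$
We have $\int_0^tm\,dl\leq T$. Hence $t^{-\alpha}I_\alpha$ is positive and non-decreasing in $\alpha$, and $I_2\leq2tI_1$. Write
$$q_s=2\partial_s(s^{b+1}f_s)+\beta s^bf_s,\qquad\beta=N_b-2b-2\geq0.$$
Integrating (\ref{bal}) against $dV(x)$ gives $2I_{b+1}'+\beta I_b\geq0$. Here $I_{b+1}$ is locally absolutely continuous by Fubini's theorem, using (\ref{kato}) and the bound on $\partial_sH_s$. There is no boundary term at $s=0$, because $\mu$ has no atoms. We write the inequality as
\begin{equation}\label{mono}
2tI_{b+1}'\geq-\beta\,(I_{b+1}-w),\qquad w(t)=\int_0^tl(t-l)^bm(l,t)\,dl\geq0.
\end{equation}

We also need a bound at $t=1$. The function
$$T(1)-\int_0^lm(l',1)\,dl'=\iint K_l(x,z)H_{1-l}(z,x)\,d\nu(z)\,dV(x)$$
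is non-increasing in $l$, and its integral over $[0,1]$ is $I_1(1)$. Fix $x_0\in S$. For $l\leq1/2$ and $x\in S$, the Harnack inequality gives $H_{1-l}(z,x)\leq CH_2(z,x_0)$. So (\ref{pi}) shows that $I_1(1)\leq C$. Now (\ref{mono}) with $b=1$, $\beta=N-4$ gives $I_2\leq Ct^{2-N/2}$. Therefore, for all $b\in[\frac12,1]$ and $t\leq1$,
\begin{equation}\label{upper}
w(t)\leq I_{b+1}(t)\leq Ct^{-\beta_0/2},\qquad\beta_0=N-2b-2.
\end{equation}

\medskip\noindent{\bf Step 4. A lower bound at many scales.}
Let $r_j=2^{-j}$. We claim that if $J$ is large, and $\kappa$ is large depending on $J$, then there are at least $cJ$ integers $j\in[2,J)$ with
\begin{equation}\label{lower}
w(t)\geq ct^{-\beta_0/2}\qquad\hbox{for }\ 4r_j^2\leq t\leq16r_j^2.
\end{equation}

For each $j$, choose a maximal $r_j$-separated set of centres in $S$. Partition $S$ into Borel cells, each within distance $r_j$ of its centre. For $x$ in a cell $A$ of positive measure, put
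$$\lambda_j(x)=\frac{r_j^2\,\mu(A)}{\nu(B(x,r_j))},\qquad U_j(x)=\int_0^{r_j^2}P_s\mu(x)\,ds.$$
The Gaussian bounds and doubling give $U_{j+1}\geq c\lambda_j$ and
$$\int\frac{U_j-U_{j+1}}{\lambda_j}\,d\mu\leq C\sum_{A,A'}e^{-c\,d(A,A')^2/r_j^2}\mu(A')\leq C.$$
Also $U_0\geq c$, while $U_J\leq C2^{-\epsilon J}$ by (\ref{kato}). So on the probability space $S\times\{0,\dots,J-1\}$, the function $\xi=\log(U_j/U_{j+1})\geq0$ has mean at least $c$, and $e^\xi$ has mean at most $C$. Hence there is a set of probability at least $c$ on which $\xi\geq c$ and $U_j-U_{j+1}\leq C\lambda_j$. On this set $U_j\leq C\lambda_j$.

It follows that, for at least $cJ$ values of $j\geq2$, the set $S_j=\{U_j\leq C\lambda_j\}$ has $\mu(S_j)\geq c$. Fix such a $j$. Each cell has measure at most $Cr_j^{N-2}$. So at least $cr_j^{2-N}$ cells $A$ contain a compact set $A'\subset S_j$ with $\mu(A')\geq c\mu(A)>0$.

For such a cell, let $\lambda$ be one of the mutually comparable values of $\lambda_j$ on $A$. Put $\varphi_t=\int_0^tP_s(\mu|_{A'})\,ds$. If $z'$ is a point of $A'$ nearest to $z\in Y$, the Gaussian bounds give $H_s(z,y)\leq CH_{Cs}(z',y)$ for all $y\in A'$. So for $t=c_1r_j^2$, with $c_1$ a small constant, we have $\varphi_t\leq C\lambda$ on all of $Y$. On the other hand, $\varphi_t\geq c\lambda$ on the ball of radius $r_j/2$ about the centre of $A$. The identity $H=K+K\star H$ gives
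$$\varphi_t(z)\leq\pi_t(z)\big(\kappa^{-1}+\sup\varphi_t\big).$$
Take $\kappa\geq1/\lambda$ for each of the finitely many cells involved. Then $\pi_{r_j^2}\geq c$ on at least $cr_j^{2-N}$ disjoint balls of radius $r_j/2$.

Finally, for $4r_j^2\leq t\leq16r_j^2$, put
$$D(z,z')=\int_0^{t/4}\!\!\int K_l(z,y)H_{t/2-l}(y,z')\,dV(y)\,dl.$$
In the definition of $w$, write $lK_l(x,y)=\int_0^l\int K_{l_1}(x,z)K_{l-l_1}(z,y)\,d\nu(z)\,dl_1$. Keeping only the part where $l_1$ and $l-l_1$ are at most $t/4$, we get
$$w(t)\geq(t/2)^b\iint D(z,z')^2\,d\nu(z')\,d\nu(z).$$
The function $D(z,\cdot)$ is at most $H_{t/2}(z,\cdot)$ and has integral $\pi_{t/4}(z)$. So for $z$ in one of the balls above, it has a definite mass within distance $Cr_j$ of $z$, and its square has integral at least $c/\nu(B(z,r_j))$. Thus each ball contributes at least $c$ to the double integral. This proves (\ref{lower}).

\medskip\noindent{\bf Step 5. Conclusion.}
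Let $t_0$ be the smallest time occurring in (\ref{lower}). Then $t_0\to0$ as $J\to\infty$. By (\ref{upper}) and (\ref{lower}) we have $w\geq cI_{b+1}$ on a definite proportion of $[t_0,1]$, with respect to the measure $dt/t$. Dividing (\ref{mono}) by $tI_{b+1}$ and integrating, we get
$$ct_0^{-\beta_0/2}\leq I_{b+1}(t_0)\leq Ct_0^{-(1-c_2)\beta/2},$$
with $c_2>0$ independent of $b$ and $J$. Now $\beta-\beta_0=N(1-b)^2/(4b)$, while $\beta_0\geq2(1-b)$ because $N\geq4$. So we can fix $b<1$ with $(1-c_2)\beta<\beta_0$. Letting $J\to\infty$ gives a contradiction, and Theorem 3 is proved.

\section{Codimension 2}

We now prove Theorem 2. By (B), $Z$ is a point or a one-manifold with a locally concave density, and on a line or a circle such a density is constant. So we only have to exclude a boundary point of $Z$. Rescaling at such a point, we may suppose that $(M_i,x_i)$ converges to $\bR^{n-2}\times[0,\infty)$, with base point $o$ on the boundary.

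We use the Slicing Theorem of Cheeger and Naber \cite{CN2}, which has no non-collapsing hypothesis. It states that for each $\epsilon>0$ there is an $\eta>0$ with the following property. Suppose that $\Ric\geq-(n-1)\eta$ and that $u:B(x,2)\to\bR^{n-2}$ is $\eta$-splitting, with $u(x)=0$. Then for all $z$ in the unit ball of $\bR^{n-2}$, outside a set of measure $\epsilon$, and for all $y\in u^{-1}(z)\cap B(x,1)$ and $s\leq1/2$, there is an invertible matrix $A(y,s)$ such that $A(y,s)u$ is $\epsilon$-splitting on $B(y,s)$. As in \cite{CN2} we blow up along a slice. The harmonic radius is not available in the collapsed case, so we choose the scale differently.

Take $o(1)$-splitting maps $u_i$ on $B(x_i,2)$ with $u_i(x_i)=0$. For each fixed $r\leq1$, the image $u_i(B(x_i,r))$ covers the $r$-ball in $\bR^{n-2}$ up to a set of measure $o(1)$ \cite[Theorem 2.37]{CCT}. So we can choose regular values $z_i$ satisfying the conclusion of the Slicing Theorem with $\epsilon_i\to0$, such that $\Sigma_i=u_i^{-1}(z_i)$ contains points converging to $o$. Fix the matrices $A_i(y,s)$. For two balls of comparable size and position these differ by a matrix which is within $o(1)$ of $O(n-2)$, as one sees by averaging $G$.

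The quotients of $\bR^n$ by closed groups of translations are manifolds without boundary, and form a class closed under pointed Gromov-Hausdorff limits. So there is an $\epsilon_*>0$ such that the unit ball about a boundary point of $\bR^{n-2}\times[0,\infty)$ has pointed distance more than $2\epsilon_*$ from any unit ball in such a quotient. For $y\in\Sigma_i$, say that $(y,s)$ is {\it regular} if
\begin{itemize}
\item[(i)] $B(y,s)$, rescaled to unit size, is within pointed distance $\epsilon_*$ of a unit ball in such a quotient;
\item[(ii)] every $y'\in B(y,s/2)$ with $|A_i(y,s)(u_i(y')-z_i)|\leq s/100$ lies within distance $s/10$ of $\Sigma_i$.
\end{itemize}

For fixed large $i$, all pairs with $y\in\Sigma_i\cap\overline B(x_i,1/2)$ and $s$ sufficiently small are regular, because $z_i$ is a regular value. On the other hand there are pairs violating (i) with $y\to o$ and $s\to0$. Starting from these, we repeatedly pass to a nearby irregular pair of at most half the radius, as in 3.4. We obtain irregular pairs $(y_i,s_i)$, with $y_i\to o$ and $s_i\to0$, and numbers $R_i\to\infty$, such that every pair with $s\leq s_i/2$ and $d(y,y_i)\leq R_is_i$ is regular.

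Rescale by $s_i^{-1}$ about $y_i$ and pass to a subsequence. By (A) the limit is a product $\bR^{n-2}\times Z'$, and the maps $s_i^{-1}A_i(y_i,s_i)(u_i-z_i)$ converge to the projection. The slices converge to a non-empty closed subset $\Sigma$ of $\{0\}\times Z'$.

We claim that $\Sigma=\{0\}\times Z'$. If not, there is a point of $\{0\}\times Z'$ at distance $d\in(0,1/6)$ from $\Sigma$. Apply (ii) at points converging to a nearest point of $\Sigma$, with rescaled radius $3d$. This gives $d\leq3d/10$, which is absurd. The claim implies that $(y_i,s_i)$ satisfies (ii) for large $i$.

Suppose that the rescaled sequence does not collapse. The singular set of the limit is invariant under $\bR^{n-2}$, so by (C) it is empty. Then $Z'$ is a complete flat surface. It is orientable, because the $M_i$ are orientable and the convergence is $C^{1,\alpha}$. So $Z'$ is a plane, a cylinder or a torus.

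Suppose instead that the sequence collapses. Then $Z'$ is a point or a one-manifold, by (B). A boundary point of $Z'$ would lie in $\Sigma$, by the claim. It would give pairs violating (i) with $s\leq s_i/2$, at bounded rescaled distance from $y_i$, contrary to our choice. So $Z'$ is a point, a circle or a line.

In every case the limit is a quotient of $\bR^n$ by translations. Thus $(y_i,s_i)$ also satisfies (i) for large $i$, and so is regular. This contradiction proves Theorem 2 and completes the proof of Theorem 1.

\end{document}
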